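\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}

\newcommand\R{\mathbf{R}}
\newcommand\Z{\mathbf{Z}}
\newcommand\fn{\mathfrak n}
\newcommand\fq{\mathfrak q}
\newcommand\fz{\mathfrak z}
\DeclareMathOperator\Ad{Ad}
\DeclareMathOperator\ad{ad}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\SL{SL}
\DeclareMathOperator\diag{diag}

\newcommand\thmone{Let $(G,N)$ be a rank one ray geometry, with $N$ of any nilpotency order. If a closed $(G,N)$-manifold $M$ is not complete, then its developing map covers a connected component of $N-I$, where $I$ is a coset of a proper connected subgroup of $N$.}
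\newcommand\thmcrit{Let $(G,N)$ be a rank one ray geometry, with $N$ of any nilpotency order. A closed $(G,N)$-manifold $M$ is complete as soon as it has parallel volume or $\Aut(M)$ is not compact.}
\newcommand\thmtwo{There exists an incomplete closed affine $3$-manifold whose linear holonomy consists of positive diagonal matrices of determinant one. Its linear holonomy can be chosen to preserve a lattice of $\R^3$.}
\newcommand\cortwo{The Markus conjecture is false in every dimension $n\geq 3$, even for linear holonomy in $\SL(n,\Z)$. For all $p,q\geq 3$ there is a geodesically incomplete closed flat pseudo-Riemannian manifold of signature $(p,q)$.}

\title{Closed ray manifolds of any nilpotency order\\ and a counterexample to the Markus conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A ray geometry on a nilpotent Lie group has for isotropy the product of a diagonal group and a commuting compact group. We show that in rank one, for every nilpotency order, a closed ray manifold is complete or develops as a cover of a component of the complement of a coset. Alexandre proved this in order at most two and conjectured it in general.

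We then show that rank one is optimal, by constructing an incomplete closed affine $3$-manifold with diagonal linear holonomy and parallel volume. This disproves the Markus conjecture in every dimension at least three.
\end{abstract}

\section{Introduction}

A closed manifold modeled on a geometry without an invariant Riemannian metric may be incomplete. Fried~\cite{Fried} showed that in similarity geometry this happens in only one way: the developing map covers the complement of a point. Miner~\cite{Miner} extended this to the Heisenberg group, and Alexandre~\cite{Ale1} to nilpotent similarity geometries.

Ray geometries~\cite{Ale2,Ale3} allow the isotropy to contract some directions and expand others. The model space is a nilpotent Lie group $N$ and the group is $G=N\rtimes KA$, with $A$ diagonal and $K$ compact and centralizing $A$. The \emph{rank} is $\dim A$. The open Schubert cell of any flag manifold carries such geometries. One is led to ask:

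\emph{For which ray geometries does Fried's description of the incomplete closed manifolds remain valid?}

\vskip10pt
Alexandre gave a positive answer in rank one when $N$ is commutative~\cite{Ale2} or two-step nilpotent~\cite{Ale3}, and expected the restriction on $N$ to be unnecessary. His proof uses the fact that, in order two, left translations are affine maps in exponential coordinates. We remove the restriction by using convexity only along the center of $N$.

\begin{theorem*}[\ref{thm-one}]
\thmone
\end{theorem*}

\begin{theorem*}[\ref{thm-crit}]
\thmcrit
\end{theorem*}

In higher rank, the examples of Sullivan and Thurston~\cite{ST} already show that a developing map need not be a cover. The statement that one could hope to keep in every rank is that parallel volume implies completeness. For $N=\R^n$ it is a case of the Markus conjecture~\cite{Markus}, which predicts the completeness of every closed affine manifold with parallel volume.

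This conjecture holds for nilpotent holonomy~\cite{FGH}, for solvable holonomy of small rank~\cite{GH} and in discompacity one~\cite{Carriere}, which includes flat Lorentzian manifolds. For quotients of domains of $\R^n$, Diaf, Galiay and Hanounah recently proved it when the holonomy is virtually solvable~\cite{DGH2} and in signature $(2,2)$~\cite{DGH1}. We show that it fails for a ray geometry of rank two.

\begin{theorem*}[\ref{thm-two}]
\thmtwo
\end{theorem*}

\begin{corollary*}[\ref{cor-two}]
\cortwo
\end{corollary*}

The manifold is a finite cover of the double of the exterior of twelve closed geodesics in a flat $3$-torus. Its holonomy is metabelian and explicit. The conjecture for quotients of domains, and completeness in signature $(2,q)$ for $q\geq2$, are not decided here.

\paragraph{Organization of the paper}
Section~\ref{sec-2} fixes the setting. Theorem~\ref{thm-one} is proved in section~\ref{sec-3} and theorem~\ref{thm-crit} in section~\ref{sec-4}. Section~\ref{sec-5} contains the counterexample and can be read on its own.

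\section{Ray geometries and visibility}\label{sec-2}

Let $N$ be a simply connected nilpotent Lie group with Lie algebra $\fn$.

\begin{definition}
A \emph{ray geometry} is a pair $(G,N)$ with $G=N\rtimes KA$, where $A\subset\Aut(\fn)$ is a closed connected subgroup, diagonalizable over $\R$, and $K\subset \Aut(\fn)$ is compact and centralizes $A$. Its \emph{rank} is $\dim A$.
\end{definition}

The additional grading of $\fn$ required in~\cite{Ale3} will not be needed. A $(G,N)$-manifold $M$, always connected, has a developing map $D\colon\widetilde M\to N$ and a holonomy morphism $\rho\colon\pi_1(M)\to G$. It is \emph{complete} if $D$ is a diffeomorphism. It has \emph{parallel volume} if its holonomy preserves a left-invariant volume form.

\paragraph{Visibility}
Let $D\colon Y\to N$ be a local diffeomorphism, with $Y$ connected and Hausdorff. We regard each $v\in\fn$ as a left-invariant vector field and pull it back to $Y$. A connected set $S\subset N$ containing $e$ is \emph{visible} from $y\in Y$ if $n\mapsto D(y)n$ has a continuous lift $n\mapsto y\cdot n$ on $S$ with $y\cdot e=y$. The lift is unique. The existence of the lift of a compact path is an open condition on the path and on the starting point.

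A connected subgroup $H$ is \emph{complete} if it is visible from every point, that is, if all its vector fields are complete. It then acts freely and properly on $Y$ from the right, and $D$ is equivariant. If $N$ is visible from one point, then $D$ has a global section and is a diffeomorphism.

\paragraph{Notations in rank one}
Until the end of section~\ref{sec-4}, $A=\{a_t\}_{t\in\R}$, and $a_t$ acts by $e^{\mu t}$ on the weight space $\fn_\mu$. For the sake of induction we allow $K\times A$ to act non-faithfully. Define $\chi\colon G\to\R$ by $\chi(nka_t)=t$. Fix a $K$-invariant scalar product on $\fn$ for which the weight spaces are orthogonal, and set
\[
\fn_+=\bigoplus_{\mu>0}\fn_\mu,\qquad \fq=\bigoplus_{\mu\leq0}\fn_\mu .
\]
The corresponding subgroups satisfy $N=N_+Q=QN_+$, with unique and smooth decompositions (divide by the center and use induction).

Let $\omega$ be the left Maurer--Cartan form. If a group acts on $Y$ over a morphism $\rho$ to $G$, we write $\chi$ for $\chi\circ\rho$. A smooth function $\psi$ with $\psi(\gamma y)=\psi(y)+\chi(\gamma)$ then gives an invariant Riemannian metric
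\begin{equation}\label{eq-metric}
\|v\|_\psi=|a_{-\psi}(D^*\omega(v))|.
\end{equation}

\begin{definition}
A \emph{ray subspace} is a coset $I=pH$, where $H$ is a proper connected $A$-invariant subgroup of $N$ containing $Q$.
\end{definition}

\begin{lemma}\label{lem-slice}
Let $H$ be such a subgroup and $V=\mathfrak h^\perp$. Then $(h,v)\mapsto h\exp(v)$ is a diffeomorphism $H\times V\to N$ with constant Jacobian. The stabilizer $G_H$ of $H$ in $G$ commutes with the maps $(h,v)\mapsto(h,e^\tau v)$ and preserves a Riemannian metric on $N-H$.
\end{lemma}

\begin{proof}
The map $V\to H\backslash N$ is $A$-equivariant and is a local diffeomorphism at $0$. As $t\to-\infty$, $a_t$ contracts both spaces to their base points, because $V\subset\fn_+$ and $N=HN_+$. So this map is a diffeomorphism. The Jacobian with respect to Haar measures is invariant under $H$ and $A$, hence constant.

An element of $G_H$ acts by $(h,v)\mapsto(h_0f(h),f(v))$, with $h_0\in H$ and $f\in KA$ preserving $H$ and $V$. For the metric, use~\eqref{eq-metric} with the function $\psi(h,v)$ defined by $|a_{-\psi}(v)|=1$.
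\end{proof}

So $N-I$ is connected if $I$ has codimension at least two. In codimension one, $I$ is a level set of a morphism $N\to\R$, and $N-I$ consists of two half-spaces, which are affine in exponential coordinates.

\begin{definition}
An \emph{admissible pair} $(Y,\Gamma)$ over $N$ consists of $D\colon Y\to N$ as above and an action of a group $\Gamma$ on $Y$, over a morphism $\rho\colon\Gamma\to G$, such that $Q$ is complete and the translates of some compact set cover $Y$. The action need not be proper.
\end{definition}

\begin{lemma}\label{lem-cover}
Let $(Y,\Gamma)$ be admissible. If $D(Y)$ avoids a $\rho(\Gamma)$-invariant ray subspace $I$, then $D$ covers a component of $N-I$.
\end{lemma}

\begin{proof}
The pull-back of the metric of lemma~\ref{lem-slice} has a cocompact group of isometries, so it is complete. A local isometry defined on a complete manifold covers a component of its target.
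\end{proof}

Conversely, if $D$ covers a component of $N-I$, then $I$ is the frontier of $D(Y)$ and is therefore invariant.

\section{Closed ray manifolds of rank one}\label{sec-3}

\begin{theorem}\label{thm-one}
\thmone
\end{theorem}

The theorem is the combination of two propositions.

\begin{proposition}\label{prop-Q}
Let $M$ be a closed $(G,N)$-manifold. After possibly replacing $a_t$ by $a_{-t}$, the pair $(\widetilde M,\pi_1(M))$ is admissible.
\end{proposition}

\begin{proposition}\label{prop-adm}
Let $(Y,\Gamma)$ be admissible. Either $D$ is a diffeomorphism or it covers a component of the complement of a ray subspace.
\end{proposition}

\subsection{Complete directions}

We use an observation common to~\cite{Carriere,Ale2,DGH2}: incompleteness propagates along the directions that are not contracted.

\begin{proof}[Proof of proposition~\ref{prop-Q}]
Choose a smooth function $\psi$ on $\widetilde M$ with $\psi(\gamma x)=\psi(x)+\chi(\gamma)$. The metric~\eqref{eq-metric} is complete. By compactness of $M$, the exponential $U_0$ of a small ball of $\fn$ has the following property: $a_{\psi(x)}(U_0)$ is visible from every $x$, and $|\psi(x\cdot n)-\psi(x)|\leq1$ on it.

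The vector fields of $\fn_0$ have constant norm, so they are complete. If $N_+$ is complete, then so is $N_+\exp(\fn_0)$, and we conclude by reversing $t$. Assume that $N_+$ is not complete.

A right-invariant Riemannian metric on $N$ induces a complete metric on $N/Q\cong N_+$, for which left translation by $n$ is $\|\Ad n\|$-Lipschitz. Let $r(x)\in(0,\infty]$ be the infimum of the lengths of the paths $u\colon[0,1]\to N_+$, $u(0)=e$, such that $D(x)u$ has no lift starting at $x$. Having no lift is a closed condition. So, by the Arzel\`a--Ascoli theorem, $r$ is lower semicontinuous and the infimum is attained when it is finite. Also
\begin{equation}\label{eq-rpsi}
r(x)\to\infty\quad\text{when}\quad\psi(x)\to+\infty,
\end{equation}
since the sets $a_t(U_0)\cap N_+$ exhaust $N_+$.

Suppose that $r(x)<\infty$. Take a shortest path $u$, with a lift $c$ defined exactly on $[0,1)$. Given $t$, for $s$ close to $1$ the set $u(s)^{-1}u([s,1])$ lies in $a_t(U_0)\cap N_+$. As $c$ does not extend, $\psi(c(s))<t$. Hence $\psi(c(s))\to-\infty$. In particular, all the sets $a_{\psi(c(s))}(U_0)$ contain a fixed neighborhood of $e$ in $Q$.

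For $q\in Q$ close to $e$, write $q^{-1}u(s)=u'(s)q'(s)^{-1}$ with $u'(s)\in N_+$ and $q'(s)\in Q$. Then $q'(s)$ is uniformly close to $e$. The path $c(s)\cdot q'(s)$ starts at $x\cdot q$ and lifts $D(x)qu'(s)$, and $\psi$ tends to $-\infty$ along it. Since $u'Q=q^{-1}uQ$, we get
\[
r(x\cdot q)\leq\|\Ad q^{-1}\|\,r(x).
\]
Together with lower semicontinuity, this gives
\begin{equation}\label{eq-gronwall}
r(x(\tau))\leq e^{\|\ad v\|\,|\tau|}\,r(x(0))
\end{equation}
along every integral curve $x(\tau)$ of a field $v\in\fq$.

The nonempty set $\{r<\infty\}$ is thus saturated by the two complementary foliations tangent to $\fq$ and $\fn_+$. So it is $\widetilde M$. By~\eqref{eq-rpsi} and~\eqref{eq-gronwall}, $\psi$ is bounded above along $x(\tau)$ for bounded $\tau$. The weights of $\fq$ are non-positive, so $\|v\|_\psi$ is bounded there too. Hence $v$ is complete.
\end{proof}

\subsection{Scales}

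We prove proposition~\ref{prop-adm} by induction on $\dim N$. For the rest of this section, $(Y,\Gamma)$ is admissible and $D$ is not a diffeomorphism.

Let $B$ be the exponential of the open unit ball of $\fn_+$, and $U$ that of the closed unit ball of $\fn$. The open sets $B_t=a_t(B)Q$ increase with $t$ and exhaust $N$. Define
\[
\varphi(y)=\sup\{t : B_t\text{ is visible from }y\}.
\]
Since $Q$ is complete, $B_t$ is visible as soon as $a_t(B)$ is. Hence $\varphi$ is locally bounded below. It is finite because $N$ is not visible. If $B_t$ is visible from $y_j$ and $y_j\to y$, then the closure of $a_{t'}(B)$ is visible from $y$ for every $t'<t$. So $\varphi$ is upper semicontinuous, and locally bounded. Finally $\varphi(\gamma y)=\varphi(y)+\chi(\gamma)$.

From now on, $y\cdot n$ refers to the lift over $B_{\varphi(y)}$. For $n=uq$ it is obtained by following the flows of $\log u$ and $\log q$, so it is continuous in $(y,n)$. To \emph{normalize} a sequence $y_j$ is to extract a subsequence and choose $\gamma_j\in\Gamma$ such that $\gamma_jy_j$ converges. Then $\varphi(y_j)+\chi(\gamma_j)$ is bounded.

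\begin{lemma}\label{lem-P}
For every $m$ there is $m'$ with the following property. If $n\in a_t(U)$ and $\varphi(y)\geq t+m'$, then $y\cdot n$ is defined, $\varphi(y\cdot n)\geq t+m$, and $(y\cdot n)\cdot n'=y\cdot(nn')$ for $n'\in B_{t+m}$.
\end{lemma}

\begin{proof}
The set $Ua_m(B)$ is relatively compact, so $UB_m\subset B_{m'}$ for some $m'$. Apply $a_t$ and use the uniqueness of lifts.
\end{proof}

\subsection{Fried dynamics along the center}

Suppose that some nontrivial connected $KA$-invariant central subgroup $Z$ is complete. Then $(Y/Z,\Gamma)$ is admissible over $N/Z$, and $Y/Z\to N/Z$ is not a diffeomorphism. The induction hypothesis and lemma~\ref{lem-cover} conclude. \emph{We may therefore assume that no such subgroup is complete.}

Let $\fz$ be a nonzero weight space, of weight $\lambda$, in the last nonzero term of the lower central series of $\fn$. The central subgroup $Z=\exp(\fz)$ is not complete, so $\lambda>0$. By a \emph{leaf} we mean a leaf of the foliation of $Y$ tangent to $\fz$. Leaves are locally Euclidean. We identify $Z$ with $\fz$ and write $y+w$ for the time one flow of $w\in\fz$. Centrality gives the following \emph{transport principle}:
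\begin{quote}
if $x(\tau)$ is a path in a leaf and $n\in B_{\varphi(x(\tau))}$ for all $\tau$, then $x(\tau)\cdot n$ is a path in a leaf, with the same velocity in $\fz$.
\end{quote}

Let $d(y)\in(0,\infty]$ be the radius of the largest open ball of $\fz$, centered at $0$, that is visible from $y$. Set $s=e^{\lambda\varphi}$. Then
\[
d\geq s,\qquad d(\gamma y)=e^{\lambda\chi(\gamma)}d(y),\qquad d(y\cdot q)=d(y)\quad(q\in Q).
\]
On each leaf, $d$ is either infinite, or finite and $1$-Lipschitz. Let
\[
T=\{d=\infty\},\qquad W=\{d<\infty\}\neq\emptyset .
\]
For $y\in W$, choose a unit vector $\nu(y)\in\fz$ such that, for $\tau\geq0$, the point $y+\tau\nu(y)$ is defined exactly when $\tau<d(y)$. Along this segment, $d=d(y)-\tau$.

\begin{lemma}\label{lem-tubes}
The set $T$ is open and $\Gamma$ acts cocompactly on $T/Z$. There is a constant $C$ such that $s\leq d\leq Cs$ on $W$.
\end{lemma}

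\begin{proof}
We start with an observation.
\begin{quote}
$(*)$ Suppose that $y_j\to y$, and that $\varphi\geq t$ on visible balls of radii $R_j\to\infty$ about $y_j$ in their leaves. Then $y$ is interior to $T$.
\end{quote}
Indeed, any $y'$ close to $y$ is $y_j\cdot n_j$ with $n_j\in B_t$ for large $j$. By transport, $d(y')\geq R_j$.

Now let $d(y_j)/s(y_j)\to\infty$, infinite values being allowed. Choose $R_j\to\infty$ with $3R_js(y_j)<d(y_j)$. We use the standard point selection argument of Ekeland and Hofer. If the ball of radius $R_js(y_j)$ about $y_j$ contains a point where $s<s(y_j)/2$, replace $y_j$ by that point and repeat. All these balls lie in a compact ball of twice the initial radius, on which $s$ has a positive lower bound. So the process stops. After normalization, $(*)$ applies to the resulting points. The interior of $T$ is $\Gamma$-invariant and is a union of leaves, so it contains infinitely many of the original $y_j$.

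Applied to a constant sequence in $T$, this shows that $T$ is open. Applied to sequences in $W$, it shows that $d/s$ is bounded on $W$.

The group $Z$ acts on the open set $T$, so $\varphi$ is bounded below on each leaf of $T$. Choose in each of these leaves a point where $\varphi$ exceeds its infimum by less than $1$. By $(*)$, any sequence of chosen points converges, after normalization, to a point of $T$. So the translates of a compact subset of $T$ contain all of them.
\end{proof}

\begin{lemma}\label{lem-holder}
There is $C_1$ with the following property. If $x\in W$, $n\in a_t(U)$ and $d(x)\geq C_1e^{\lambda t}$, then $x\cdot n$ is defined. If moreover $x\cdot n\in W$, then
\[
|d(x\cdot n)-d(x)|\leq C_1e^{\lambda t}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem-P} is uniform in $t$, so we write the proof for $t=0$. Choose $m_0$ with $U\subset B_{m_0}$, set $\eta=Ce^{\lambda m_0'}$, and choose $m_1$ with $e^{\lambda m_1}>\eta$.

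Suppose that $d(x)\geq\eta$. Follow $\nu(x)$ up to the point $x_1$ where $d=\eta$. On this segment $\varphi\geq m_0'$, so it can be transported by $n$, and $x_1=(x_1\cdot n)\cdot n^{-1}$. Since $\varphi(x_1)<m_1$, lemma~\ref{lem-P} gives $\varphi(x_1\cdot n)<m_1'$. Therefore
\[
d(x\cdot n)\leq d(x)+d(x_1\cdot n)\leq d(x)+Ce^{\lambda m_1'}.
\]
If in addition $d(x)\geq Ce^{\lambda m_1'}$, then $d(x\cdot n)\geq\eta$, and we can exchange the roles of $x$ and $x\cdot n$.
\end{proof}

The next lemma is Fried's theorem~\cite{Fried} for our leaves, which need not have compact quotients. Its first step adapts his half-space argument.

\begin{lemma}\label{lem-fried}
Let $L\subset W$ be a leaf. There is a proper affine subspace $J$ of the coset $D(L)Z$ such that $L$ covers a component of the complement of $J$, and $d$ is the distance to $J$.
\end{lemma}

\begin{proof}
Fix $y\in L$. Set $\nu=\nu(y)$, $p=d(y)\nu$ and $E=\{w\in\fz:\langle w,\nu\rangle<0\}$.

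\emph{Step 1: the half-space $p+E$ is visible from $y$.}
Let $\epsilon_j\to0^+$ and $y_j=y+(p-\epsilon_j\nu)$. Normalize, so that $y_j'=\gamma_jy_j\to y'\in W$. The linear part of $\gamma_j$ acts on $\fz$ as $c_jk_j$, with $c_j>0$ and $k_j$ orthogonal, and we may assume that $k_j\to k$. By lemma~\ref{lem-tubes}, $c_j\epsilon_j=d(y_j')$ stays between two positive constants.

Apply $\gamma_j$ to the ball of radius $d(y)$ about $y$. We get visible balls with radii tending to infinity. The point $y_j'$ lies at distance $c_j\epsilon_j$ from the boundary, in the direction $k_j\nu$. On these balls $d$ is at least the distance to the boundary, and $s\geq d/C$. Hence there is $t$ such that every compact convex set $S$ with $0\in S\subset k\overline E$ is, for large $j$, visible from $y_j'$ with $\varphi\geq t$ on $y_j'+S$.

Write $y_j'=y'\cdot n_j$ with $n_j\to e$. By transport and upper semicontinuity, $k\overline E$ is visible from $y'$, and $\varphi\geq t$ on $y'+k\overline E$. We now transport back: for large $j$, the \emph{whole} half-space $k\overline E$ is visible from $y_j'$, and
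\begin{equation}\label{eq-back}
y_j'+w=(y'+w)\cdot n_j\qquad(w\in k\overline E).
\end{equation}
So $k_j^{-1}k\overline E$ is visible from $y_j$. For large $j$ this half-space contains the segment from $y_j$ to $y$. Letting $j\to\infty$ proves step 1.

It follows that $d(y+w)\geq d(y)-\langle w,\nu(y)\rangle$ for $w\in p+E$. This holds at every point of $W$. So $d$ is locally convex on the leaves of $W$, with subgradient $-\nu$.

\emph{Step 2: the function $w\mapsto d(y+(p+w))$ is positively homogeneous on $E$.}
By~\eqref{eq-back} and lemma~\ref{lem-holder}, $d(y_j'+w)-d(y'+w)$ is bounded, uniformly for $w\in k\overline E$ and $j$ large. Since $c_j\to\infty$ and $d$ is $1$-Lipschitz, for $w\in E$ we have
\[
d(y+(p+w))=c_j^{-1}d\big(y_j'+c_jk_j(w+\epsilon_j\nu)\big)=c_j^{-1}d(y'+c_jkw)+o(1).
\]
By convexity, $c^{-1}d(y'+ckw)$ has a limit as $c\to\infty$. This limit is homogeneous in $w$.

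\emph{Step 3.}
Identify a small ball $O\subset L$ with a ball of $\fz$, and set $b(x)=x+d(x)\nu(x)$. For $x,x'\in O$, the function $d$ is homogeneous about $b(x)$ and has the subgradient $-\nu(x')$ at $x'$. Euler's identity gives
\[
d(x')=\langle\nu(x'),b(x)-x'\rangle .
\]
The left side does not depend on $x$. So $\nu(x')$ is orthogonal to the affine span $J$ of $b(O)$, and $d$ is the distance to $J$ on $O$. Thus $d^2$ is locally a polynomial in $D$. As $L$ is connected, $d$ is the distance to the same $J$ on all of $L$. So $D(L)$ avoids $J$, and every ball centered at $D(x)$ and avoiding $J$ lifts through $x$. This is the covering property.
\end{proof}

\subsection{The set of incomplete leaves}

\begin{lemma}\label{lem-all}
If $W=Y$, then $N=Z$.
\end{lemma}

\begin{proof}
Let $v$ be a unit vector of weight $\mu<\lambda$. If $\mu\leq0$, its flow is complete and preserves $d$. If $\mu>0$, lemma~\ref{lem-holder} with $e^{\mu t}=|\tau|$ gives
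\[
|d(y\cdot\exp(\tau v))-d(y)|\leq C_1|\tau|^{\lambda/\mu}
\]
for small $\tau$. So $d$ is constant along the integral curves of $v$. Then $\varphi$ is bounded below along them, and $v$ is again complete.

Suppose that $N$ is not commutative. Then $\fz$ is spanned by brackets $w=[v,v']$ of weight vectors whose weights add up to $\lambda>0$. We can assume that $v$ has weight less than $\lambda$. Fix $y\in Y$. For $\sigma>0$ small enough, the composition of flows
\[
\tau\longmapsto y\cdot\exp(\tau v)\cdot\exp(\sigma v')\cdot\exp(-\tau v)\cdot\exp(-\sigma v')
\]
is defined for \emph{all} $\tau\in\R$. Indeed, the flow of $v$ preserves $d$. By lemma~\ref{lem-holder}, the flows of $\pm\sigma v'$ are defined on $\{d\geq d(y)/2\}$ and change $d$ by at most $d(y)/2$. This curve starts at $y$ and lifts $D(y)\exp(\tau\sigma w)$. So every such $w$ is complete, and $Z$ is complete, a contradiction.

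Hence $N$ is commutative. In that case we were free to take for $\lambda$ the largest weight of $\fn$, and we make this choice. Any other weight space would then be central and complete, which we have excluded.
\end{proof}

\begin{lemma}\label{lem-nowhere}
If $W$ has an interior point, then $W=Y$.
\end{lemma}

\begin{proof}
Let $L\subset W$ be a leaf. By lemma~\ref{lem-fried}, $L\cap\{d\geq R\}$ is connected for every $R$, and every point of $L$ is joined to it by a path along which $d$ does not decrease. By transport, for $n\in N$ all the points $x\cdot n$ with $x\in L$ and $d(x)$ large lie in a single leaf, which we denote by $L\cdot n$. This construction is $\Gamma$-equivariant, and:
\begin{enumerate}
\item $(L\cdot n)\cdot n'=L\cdot(nn')$ if $L\cdot n\subset W$, by lemma~\ref{lem-P};
\item $x\cdot n\in L\cdot n$ if $x\in L$, $n\in B_t$ and $Ce^{\lambda t}\leq d(x)$.
\end{enumerate}

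Suppose that $L$ contains an interior point of $W$. By (2) and the $Q$-invariance of $W$, there is $t$ such that $L\cdot n\subset W$ for all $n\in B_t$. Take $x_j\in L$ with $d(x_j)\to0$ and normalize. Then $\chi(\gamma_j)\to+\infty$, and $\gamma_jx_j$ converges to a point of a leaf $L'\subset W$. By (2), $\gamma_jL=L'\cdot n_j$ with $n_j\to e$. Also $(\gamma_jL)\cdot n\subset W$ for $n\in B_{t+\chi(\gamma_j)}$. By (1), $L'\cdot n\subset W$ for all $n\in N$.

The union of the leaves $L'\cdot n$ is open, by (1) and (2). It is also closed. Indeed, a leaf $L''$ meeting its closure lies in $W$ and satisfies $L''\cdot n'=L'\cdot n$ for some $n,n'$, whence $L''=L'\cdot(nn'^{-1})$. So this union is $Y$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{prop-adm}]
If $W=Y$, lemmas~\ref{lem-all} and~\ref{lem-fried} conclude. Otherwise $T$ is open and dense. Let $T_0$ be a component of $T$, with stabilizer $\Gamma_0$ and frontier $F\subset W$. Note that $F\neq\emptyset$.

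\emph{The component $T_0$.}
By lemma~\ref{lem-tubes}, $(T_0/Z,\Gamma_0)$ is admissible over $N/Z$. The map $T_0/Z\to N/Z$ is not a diffeomorphism, since $D$ has no global section. By induction, $T_0$ covers a component $\Omega$ of $N-I_1$, where $I_1=p_1H_1$ is a ray subspace and $Z\subset H_1$.

Let $O$ be a chart of $D$ meeting $T_0$, with $D(O)\cap\Omega$ connected. By path lifting,
\begin{equation}\label{eq-trace}
T_0\cap O=O\cap D^{-1}(\Omega).
\end{equation}
So $F$ is a closed submanifold and $D\colon F\to I_1$ is a local diffeomorphism. Around a point of $F$, take for $D(O)$ a product of balls in the coordinates of lemma~\ref{lem-slice}. Then $D(O)\cap\Omega$ carries $\pi_1(\Omega)$, and the cover $T_0\to\Omega$ has a section over it. So this cover has one sheet. As $Y$ is Hausdorff, $D$ is injective on $\overline{T_0}=T_0\cup F$.

\emph{The components of $T$ form a locally finite family.}
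If some $I_1$ has codimension at least two, then $\overline{T_0}$ is open by~\eqref{eq-trace}, so $T=T_0$. Otherwise every component develops onto a half-space. Suppose that distinct components $T_j$ contain points $x_j\to x$. Take a chart around $x$ whose image is a ball in exponential coordinates. By~\eqref{eq-trace}, each $T_j$ contains the full trace of its half-space on this ball. After extraction the unit normals converge, and two of these traces meet. This is impossible.

\emph{The frontier $F$.}
By local finiteness, $\Gamma_0$ acts cocompactly on $F$. So each component $F_0$ of $F$, with its stabilizer in $\Gamma_0$, is admissible over $H_1\cong I_1$. The map $F_0\to I_1$ is not a diffeomorphism, because $F_0\subset W$ and $Z\subset H_1$. By induction, $D(F_0)$ is a component of $I_1-I(F_0)$ for a ray subspace $I(F_0)\subsetneq I_1$.

The sets $D(F_0)$ are pairwise disjoint. So either $F$ is connected, or it consists of two half-spaces of $I_1$ with parallel boundaries. We claim that in the second case the boundaries coincide. The stabilizer of $F_0$ preserves both of them. It contains an element with $\chi\neq0$: otherwise it would preserve the pull-back of a left-invariant metric, and $F_0$ would cover $I_1$. This element acts on the line of parallel hyperplanes with a ratio of modulus different from $1$, since they are $Q$-invariant. So it fixes only one of them, which proves the claim.

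Thus $I(T_0)=I(F_0)$ does not depend on $F_0$, and $D(\overline{T_0})$ avoids it.

\emph{Conclusion.}
Suppose that the closures of two distinct components of $T$ meet. Near a common point, they are opposite half-spaces by~\eqref{eq-trace}. So they have the same $I_1$, their frontiers share a component, and they have the same $I(T_0)$. The closures form a locally finite cover of the connected space $Y$. Hence $I=I(T_0)$ does not depend on $T_0$. It is $\rho(\Gamma)$-invariant and $D(Y)$ avoids it. Lemma~\ref{lem-cover} applies.
\end{proof}

\section{Parallel volume and automorphisms}\label{sec-4}

An \emph{automorphism} of $M$ is a diffeomorphism whose lifts $\widetilde f$ satisfy $D\circ\widetilde f=g\circ D$ for some $g\in G$. The volume argument below is that of~\cite{Fried,Ale3}.

\begin{theorem}\label{thm-crit}
\thmcrit
\end{theorem}

\begin{proof}
Assume that $M$ is not complete. By propositions~\ref{prop-Q} and~\ref{prop-adm}, and after a translation, $D$ covers a component of $N-H$ with $H$ as in lemma~\ref{lem-slice}. The holonomy lies in $G_H$.

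The flow $(h,v)\mapsto(h,e^\tau v)$ commutes with $G_H$, so it induces a flow on $M$. It multiplies a parallel volume form by $e^{\tau\dim V}$. As $M$ is closed and $\dim V>0$, there is no such form.

The element $g\in G$ attached to an automorphism preserves $D(\widetilde M)$, hence its frontier $H$. So $\Aut(M)$ preserves the Riemannian metric induced on $M$ by lemma~\ref{lem-slice}. It is closed in the isometry group of this metric, because $KA$ is closed in $\Aut(\fn)$. Hence it is compact.
\end{proof}

\section{Rank two and the Markus conjecture}\label{sec-5}

\begin{theorem}\label{thm-two}
\thmtwo
\end{theorem}

We deform the Euclidean structure of a $3$-torus outside twelve closed geodesics. After the deformation, the holonomy along each geodesic contracts its direction and expands the two others. This allows us to replace a tube around the geodesic by a collar ending in a totally geodesic torus, and then to take the double.

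The configuration of lines is the one in Thurston's description of the Borromean rings~\cite[ch.~13]{Thurston}. The collar is a radiant piece of the kind found in~\cite{ST,Benoist}. Deforming cusps into totally geodesic tori in order to double is also the strategy of~\cite{BDL} in convex projective geometry. The notations of the previous sections are no longer in use.

\subsection{A periodic family of lines}

We call \emph{rods} the lines of $\R^3$ given by one of the conditions
\[
(y,z)\in(2\Z+1)\times2\Z,\qquad (z,x)\in(2\Z+1)\times2\Z,\qquad (x,y)\in(2\Z+1)\times2\Z .
\]
Distinct rods are at distance at least $1$. They are permuted by the group $\Lambda$ of the maps
\[
(x,y,z)\mapsto\big((-1)^kx+2i,\ (-1)^iy+2j,\ (-1)^jz+2k\big),\qquad i,j,k\in\Z .
\]
This group contains $4\Z^3$ as a normal subgroup and is generated by
\[
a=(x+2,-y,z),\qquad b=(x,y+2,-z),\qquad c=(-x,y,z+2).
\]
It acts simply transitively on the tiles of the cubical tiling containing $C=[-1,1]^3$. The cyclic permutation $\sigma(x,y,z)=(z,x,y)$ preserves $C$ and the family of rods. It conjugates $a$ to $b$, $b$ to $c$ and $c$ to $a$.

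The rods avoid the open cubes and the vertices. They cut each face into two half-faces and each edge into two half-edges. Every half-face is, in a unique way, the image by some $g\in\Lambda$ of one of the six half-faces
\[
\{x=1,\ \pm y>0\},\qquad\{y=1,\ \pm z>0\},\qquad\{z=1,\ \pm x>0\}
\]
of $C$. It then separates $gC$ from $gaC$, $gbC$ or $gcC$ respectively. Given six affine maps $a_\pm,b_\pm,c_\pm$, we label the crossing of this half-face out of $gC$ by $a_\pm$, $b_\pm$ or $c_\pm$ respectively. The opposite crossing gets the inverse label.

Let $\Pi$ be the group of all the lifts of elements of $\Lambda$ to the universal cover of the complement of the rods. Let $\rho_0\colon\Pi\to\Lambda$ be the projection, and fix a lift $\widetilde C$ of the interior of $C$.

\begin{lemma}\label{lem-pres}
Assume that, for both choices of signs,
\begin{equation}\label{eq-rel}
a_+=b_\pm a_-b_\mp,\qquad b_+=c_\pm b_-c_\mp,\qquad c_+=a_\pm c_-a_\mp .
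\end{equation}
For $g\in\Pi$, let $\rho(g)$ be the product, from left to right, of the labels along a generic path from $\widetilde C$ to $g\widetilde C$. Then $\rho$ is well defined and is a morphism. If $a_\pm=a$, $b_\pm=b$ and $c_\pm=c$, then $\rho=\rho_0$.
\end{lemma}

\begin{proof}
A generic homotopy avoids the vertices and crosses half-edges finitely many times. So we must check that the product around each half-edge is trivial. The four cubes around the edge $\{x=y=1\}$ are $C$, $aC$, $bC$ and $baC=ab^{-1}C$. Pulling them back to $C$ identifies this edge with the four vertical edges of $C$. Up to $\Lambda$ and cyclic permutation, it is therefore enough to treat the half-edges $\{x=y=1,\ \pm z>0\}$.

There are two ways to go around this half-edge from $C$ to $baC$. The first one enters $aC$, with label $a_+$. Since $a^{-1}(1,1,z)=(-1,-1,z)$, it leaves $aC$ through
\[
a\{y=-1,\ \pm z>0\}=ab^{-1}\{y=1,\ \mp z>0\},
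\]
with label $b_\mp^{-1}$. The second one enters $bC$, with label $b_\pm$. Since $b^{-1}(1,1,z)=(1,-1,-z)$, it leaves $bC$ through $b\{x=1,\ y<0\}$, with label $a_-$. The condition is $a_+b_\mp^{-1}=b_\pm a_-$, which is~\eqref{eq-rel}. Finally, $\rho$ is a morphism because the labels are $\Lambda$-invariant.
\end{proof}

\subsection{The holonomy}

Let $\varepsilon>0$ be small and $\varepsilon^2<\eta<2\varepsilon^2$. All limits are taken as $\varepsilon\to0$ and are uniform in $\eta$. Set
\[
\alpha=e^{-\varepsilon-\eta},\quad\beta=e^{\varepsilon},\quad\gamma=e^{\eta},\qquad t=\frac{2(\gamma-1)}{\alpha-1},\quad w=\frac{2(\gamma-1)}{\beta+1}.
\]
Then $\alpha\beta\gamma=1$, and both $t$ and $w$ tend to $0$. Define affine maps of $\R$ by
\begin{align*}
f_+(x)&=\alpha\beta x+2,& g_+(x)&=\beta\gamma x+t,& h_+(x)&=-\gamma\alpha x-w,\\
f_-(x)&=(\alpha x+2)/\beta,& g_-(x)&=(\beta x-t)/\gamma,& h_-(x)&=(w-\gamma x)/\alpha,
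\end{align*}
and affine maps of $\R^3$, acting coordinate by coordinate, by
\[
a_\pm=(f_\pm,h_\pm,g_\pm),\qquad b_\pm=(g_\pm,f_\pm,h_\pm),\qquad c_\pm=(h_\pm,g_\pm,f_\pm).
\]
They tend to $a$, $b$ and $c$, and conjugation by $\sigma$ permutes them cyclically. Their determinants are $-1$, since $\det a_+=-(\alpha\beta\gamma)^2$ and $\det a_-=-1$.

\begin{lemma}
These maps satisfy~\eqref{eq-rel}.
\end{lemma}

\begin{proof}
By symmetry it is enough to check the three coordinates of $a_+=b_\pm a_-b_\mp$. Using $(\alpha-1)t=(\beta+1)w=2(\gamma-1)$, we find
\begin{align*}
g_+f_-g_-(x)&=\alpha\beta x+2\gamma-(\alpha-1)t=f_+(x),\\
g_-f_-g_+(x)&=\alpha\beta x+\big((\alpha-1)t+2\big)/\gamma=f_+(x),\\
f_+h_-f_-(x)&=-\gamma\alpha x+\beta w-2(\gamma-1)=h_+(x),\\
f_-h_-f_+(x)&=-\gamma\alpha x+\big(w-2(\gamma-1)\big)/\beta=h_+(x),\\
h_+g_-h_-(x)&=\beta\gamma x+\alpha t-(\beta+1)w=g_+(x),\\
h_-g_-h_+(x)&=\beta\gamma x+\big((\beta+1)w+t\big)/\alpha=g_+(x).\qedhere
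\end{align*}
\end{proof}

We obtain a morphism $\rho$ from $\Pi$ to the group $G^\pm$ of the affine maps whose linear part is diagonal with determinant $\pm1$. It tends to $\rho_0$ pointwise.

Around the rod $\{y=1,z=0\}$, use the cylindrical coordinates
\begin{equation}\label{eq-cyl}
F_0(s,\theta,u)=(4s,\ 1-u\cos2\pi\theta,\ u\sin2\pi\theta),\qquad 0<u<1/2,
\end{equation}
lifted so that $s=\theta=0$ lies in $\widetilde C$. From there, increasing $s$ by $1$ crosses the labels $a_+$ and then $a_-$. Increasing $\theta$ by $1$ crosses $b_+$ and then $b_-^{-1}$. The holonomies of this longitude and this meridian are therefore
\begin{align*}
\ell=a_+a_-&=\big(\alpha^2x+2(\alpha+1),\ \gamma^2y-(\gamma+1)w,\ \beta^2z-(\beta-1)t\big),\\
m=b_+b_-^{-1}&=\big(\gamma^2x+(\gamma+1)t,\ \beta^2y-2(\beta-1),\ \alpha^2z-(\alpha+1)w\big).
\end{align*}
Both fix the point
\[
o=(o_1,o_2,o_3)=\Big(\frac2{1-\alpha},\ \frac2{1+\beta},\ \frac t{1+\beta}\Big).
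\]
They generate a free abelian group of rank two, so $(s,\theta,u)\in\R^2\times(0,1/2)$ are global coordinates on the lifted tube. Note that $o_1\to+\infty$ and $(o_2,o_3)\to(1,0)$.

\subsection{The collar}

Choose smooth functions $r$ and $\xi$ on $[0,1/2)$ such that
\begin{itemize}
\item $r'\geq0$ and $\xi'\geq0$, and they never vanish simultaneously;
\item $(r,\xi)=(1/16,u)$ for $u$ near $0$;
\item $(r,\xi)=(u,o_1)$ for $u\geq1/8$.
\end{itemize}
On $\R^2\times[0,1/2)$, define
\begin{equation}\label{eq-F}
F(s,\theta,u)=o+\big(-\alpha^{2s}\gamma^{2\theta}\,\xi,\ -\gamma^{2s}\beta^{2\theta}\,r\cos2\pi\theta,\ \beta^{2s}\alpha^{2\theta}\,r\sin2\pi\theta\big).
\end{equation}
By construction $F(s+1,\theta,u)=\ell F(s,\theta,u)$ and $F(s,\theta+1,u)=mF(s,\theta,u)$.

\begin{lemma}\label{lem-collar}
For small $\varepsilon$, the map $F$ is an immersion. On compact subsets of $\{u\geq1/8\}$ it tends to $F_0$ in the $C^1$ topology.
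\end{lemma}

\begin{proof}
Write $\mathsf c=\cos2\pi\theta$, $\mathsf s=\sin2\pi\theta$ and $\kappa=\varepsilon+\eta$. Up to a common invertible diagonal matrix, the vectors $\frac12\partial_sF$, $\frac12\partial_\theta F$ and $\partial_uF$ are the rows of
\[
\begin{pmatrix}
-\kappa\xi&\eta r\mathsf c&\varepsilon r\mathsf s\\
\eta\xi&r(\varepsilon\mathsf c-\pi\mathsf s)&r(\pi\mathsf c-\kappa\mathsf s)\\
\xi'&r'\mathsf c&r'\mathsf s
\end{pmatrix}.
\]
With $\Delta=\varepsilon^2+\varepsilon\eta+\eta^2$, the determinant of this matrix is
\begin{equation}\label{eq-det}
\xi'r^2\Big(\pi(\eta\mathsf c^2+\varepsilon\mathsf s^2)-\Delta\,\mathsf{cs}\Big)+r'r\xi\Big(\pi(\varepsilon+\eta)-2\Delta\,\mathsf{cs}\Big).
\end{equation}
Both parentheses are positive when $\Delta<2\pi\sqrt{\varepsilon\eta}$. This holds for small $\varepsilon$, since $\Delta=O(\varepsilon^2)$ and $\sqrt{\varepsilon\eta}>\varepsilon^{3/2}$. The coefficients $\xi'r^2$ and $r'r\xi$ are non-negative and never both zero. So~\eqref{eq-det} is positive.

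For $u\geq1/8$, the first coordinate of $F$ is
\[
2\,\frac{1-e^{-2\kappa s+2\eta\theta}}{1-e^{-\kappa}}.
\]
It tends to $4s$, with its derivatives, because $\kappa\to0$ and $\eta/\kappa\to0$. The convergence of the two other coordinates is immediate.
\end{proof}

The positivity of the first parenthesis in~\eqref{eq-det} is where we use that $\ell$ expands \emph{both} directions normal to the rod.

\subsection{The closed manifold}

\begin{proof}[Proof of theorem~\ref{thm-two}]
Remove the rods from $\R^3/4\Z^3$. Compactify by allowing $u=0$ in the cylindrical coordinates around each of them. We get a compact connected manifold $X$ bounded by twelve tori, with disjoint collars $\{u<1/2\}$. The group $\pi_1(X)$ is the normal subgroup $\rho_0^{-1}(4\Z^3)$ of $\Pi$. Let $D_0\colon\widetilde X\to\R^3$ be the natural map. It is an immersion on the interior.

\emph{An affine structure on $X$.}
We follow the usual proof of the Ehresmann--Thurston principle~\cite{Thurston}. Choose a compactly supported smooth function $\phi\geq0$ on $\widetilde X$ whose $\pi_1(X)$-translates have sum $1$. The barycenter
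\[
D_1(p)=\sum_{g\in\pi_1(X)}\phi(g^{-1}p)\,\rho(g)D_0(g^{-1}p)
\]
is $\rho$-equivariant under $\pi_1(X)$. It tends to $D_0$ in the $C^1$ topology on compact sets.

The map $F$ is defined on one lifted collar and is equivariant under its stabilizer in $\pi_1(X)$. So it extends equivariantly to all the lifts of the same collar. The group $\Lambda$ is transitive on the rods of a given direction. For each of the three other collars of direction $x$, we use in the same way a map $\rho(g)\circ F\circ g^{-1}$, with $g\in\Pi$ chosen independently of $\varepsilon$. For the directions $y$ and $z$ we conjugate by $\sigma$, under which the whole construction is symmetric. We still denote by $F$ the resulting equivariant map on the lifts of the twelve collars.

Fix a smooth function $\zeta(u)$, equal to $1$ for $u\leq1/4$ and to $0$ for $u\geq1/3$. Extend it by $0$ outside the collars, and set
\[
D=\zeta F+(1-\zeta)D_1 .
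\]
This map is equivariant. On $\{u<1/4\}$ it is an immersion by lemma~\ref{lem-collar}. Outside $\{u<1/8\}$, it tends to $D_0$ in the $C^1$ topology on a compact fundamental domain. So for small $\varepsilon$ it is an immersion everywhere, and it defines a $(G^\pm,\R^3)$-structure on $X$.

\emph{The double.}
Let $M'$ be the double of $X$. Near a boundary torus, use the coordinates $(s,\theta,u)$, with $u<0$ on the second copy. For $u$ near $0$, formula~\eqref{eq-F} with $(r,\xi)=(1/16,u)$ makes sense for both signs of $u$. It is a local diffeomorphism by~\eqref{eq-det}, and it satisfies
\[
F(s,\theta,-u)=R\,F(s,\theta,u),\qquad R(x,y,z)=(2o_1-x,y,z).
\]
Since $R\in G^\pm$, these charts are compatible with the charts given by $D$ on both copies of $X$. The other tori are treated by the conjugate formulas. So $M'$ is a closed $(G^\pm,\R^3)$-manifold.

The signs of the diagonal entries define a morphism $\pi_1(M')\to\{\pm1\}^3$. Let $M$ be the finite cover given by its kernel. Its linear holonomy is positive and diagonal, with determinant one. Its holonomy group contains a nontrivial power of $\ell$, which fixes $o$. The holonomy group of a complete affine manifold acts freely on $\R^3$. So neither $M$ nor any of its finite covers is complete.

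\emph{An invariant lattice.}
Let $\mathcal O$ be the ring of integers of a cyclic cubic number field. The three real embeddings make $\mathcal O$ a lattice of $\R^3$, on which the totally positive units act by diagonal matrices. By Dirichlet's unit theorem, the logarithms of these matrices form a lattice $\mathcal U$ of the plane $\{x+y+z=0\}$. It is $\sigma$-invariant, because the Galois group permutes the embeddings cyclically.

Our conditions on $(\varepsilon,\eta)$ are open, so we can choose $v=(\log\alpha,\log\gamma,\log\beta)$ in $\frac1n\mathcal U$ for some integer $n\geq1$. The logarithms of the absolute values of the diagonal entries of $a_\pm$ form the vector $v\pm\sigma v$. Those of $b_\pm$ and $c_\pm$ are its cyclic permutations. So the logarithm of the linear holonomy of $M$ lies in $\frac1n\mathcal U$. On a finite cover it lies in $\mathcal U$, and the linear holonomy preserves $\mathcal O$.
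\end{proof}

The holonomy of a closed affine manifold with parallel volume preserves no proper affine subspace~\cite{GH}. So the developing image of $M$ is not a component of the complement of such a subspace. Thus $M$ shows that both theorem~\ref{thm-one} and the volume criterion of theorem~\ref{thm-crit} fail in rank two.

\begin{corollary}\label{cor-two}
\cortwo
\end{corollary}

\begin{proof}
Let $M$ be given by theorem~\ref{thm-two}, with an invariant lattice. For the first statement, take $M\times(\R/\Z)^{n-3}$.

For the second, the dual lattice defines a parallel family of lattices in the fibers of ${\rm T}^*M$. The quotient is a closed $6$-manifold. In affine coordinates $x_i$, with dual coordinates $p_i$, the metric $\sum{\rm d}x_i\,{\rm d}p_i$ is well defined on it, flat, and of signature $(3,3)$. The zero section is totally geodesic and carries the affine connection of $M$. So this metric is geodesically incomplete. Products with flat tori give the other signatures.
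\end{proof}

\end{document}
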